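\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ddbar}{i\partial\bar\partial}
\newcommand{\ub}{\underline u}
\newcommand{\R}{\mathbb R}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Bc}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\np}[1]{\langle #1\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rea}{Re}
\title[Regularization of $m$-positive currents]{Regularization of $m$-positive currents and complex Hessian equations in big classes}
\author{Claude}
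\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The a priori estimates for complex Hessian equations start from a smooth admissible function. A big class supplies only an $m$-positive current. Its potential need not be quasi-plurisubharmonic, so the theorems of Demailly and Siu do not apply to it. We prove that every closed $m$-positive $(1,1)$-current on a compact K\"ahler manifold is a limit of cohomologous currents which are smooth outside analytic subsets, with an arbitrarily small loss of $m$-positivity. In particular, every $m$-big class has a strictly admissible potential which is smooth on a Zariski open set. We also prove the sharp Morse inequality and a duality theorem for $m$-positive classes.
\end{abstract}
\maketitle

\section{Introduction}
Yau's theorem \cite{Yau} solves the complex Monge-Amp\`ere equation in a K\"ahler class. Much of its later use in geometry concerns classes which contain only a positive current \cite{DP,BEGZ}, and there it is combined with Demailly's regularization theorem \cite{De92,De94}. At the cost of a small loss of positivity, that theorem replaces a closed positive $(1,1)$-current by one which is smooth outside an analytic subset. It provides the barriers for degenerate equations, and it explains why their singularities lie on subvarieties.

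The smooth theory of complex Hessian equations is now well understood, through the work of Hou-Ma-Wu \cite{HMW}, Dinew-Ko\l odziej \cite{DK} and Sz\'ekelyhidi \cite{Sz}, and Guo-Song \cite{GS} have found a direct proof of the gradient estimate. All these estimates assume that the class has a smooth admissible representative. Numerical criteria for its existence were obtained this year by Chen-Nie-Xu \cite{CNX} and Fu-Li-Zhang-Zhang \cite{FLZZ}, and the semistable case is studied in \cite{FLZZ2}.

Outside the closure of this cone of classes, one needs a counterpart of Demailly's theorem. Pli\'s \cite{Pl} and Lu-Nguyen \cite{LN} approximate $m$-subharmonic potentials by smooth ones when the background form is the K\"ahler form. In a general class some singularities must remain, and it is not clear why they should be analytic. Indeed, for $m<n$, an $m$-subharmonic function can have poles such as $-|z|^{2-2n/m}$ at a dense set of points. Only finite powers of such a function are integrable (see \cite{Bl}, and \cite{Int} for the optimal range), and H\"ormander's method does not produce holomorphic functions from it.

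The aim of this paper is to prove a regularization theorem for arbitrary closed $m$-positive currents. The main point is that imposing a large lower bound on the complex Hessian costs almost nothing, even in a class with no smooth admissible representative. We turn to the precise statements.

Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$, with $\int_X\omega^n=1$, and let $1\le m\le n$. For a real $(1,1)$-form $\alpha$, let $\lambda(\alpha)$ be its eigenvalues with respect to $\omega$, and write
\[
\sigma_k(\alpha)\,\omega^n=\tbinom nk\alpha^k\wedge\omega^{n-k},\qquad \alpha_u=\alpha+\ddbar u .
\]
The form $\alpha$ is \emph{$m$-positive} if $\lambda(\alpha)$ lies in the closure of $\Gamma_m=\{\sigma_1>0,\dots,\sigma_m>0\}$. A real $(1,1)$-current $T$ is $m$-positive if
\[
T\wedge\alpha_1\wedge\dots\wedge\alpha_{m-1}\wedge\omega^{n-m}\ge0
\]
for all smooth $m$-positive forms $\alpha_i$. It is \emph{strictly} $m$-positive if $T-\delta\omega$ is $m$-positive for some $\delta>0$, and a class containing such a current is called \emph{$m$-big}. We say that a function $u$ \emph{has analytic polar set} if it is quasi-plurisubharmonic (quasi-psh), the set $Z=\{u=-\infty\}$ is a proper analytic subset, possibly empty, and $u$ is smooth on $X\setminus Z$. Throughout, $\chi$ is a smooth closed real $(1,1)$-form.

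\begin{theorem}[Regularization]\label{thm:main}
Let $\chi+\ddbar v$ be an $m$-positive current. For every $\eps>0$, there is a function $u$ with analytic polar set such that
\[
\|u-v\|_{L^1}<\eps,\qquad \chi+\ddbar u+\eps\omega\ \text{ is $m$-positive}.
\]
\end{theorem}

No assumption is made on the class of $\chi$ or on the singularities of $v$. For $m\ge2$ the polar set cannot be removed. For example, the exceptional divisor $E$ of the blow-up of a point defines a positive current with $\int_Ec_1(\mathcal O(E))\wedge\omega^{n-2}<0$, whereas a smooth $2$-positive form has nonnegative trace along every hypersurface.

\begin{corollary}[Hessian equations in big classes]\label{cor:big}
Suppose that the class of $\chi$ is $m$-big. Then there is a function $\ub$ with analytic polar set $Z$ such that $\chi_{\ub}$ is strictly $m$-positive. For every smooth $f>0$, there is an $m$-positive current $\chi_u$ with
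\[
\ub-C\le u\le C,\qquad \chi_u^m\wedge\omega^{n-m}=e^uf\omega^n\quad\text{on }X\setminus Z .
\]
\end{corollary}

The equation is understood in the pluripotential sense. Thus the solution is locally bounded outside an analytic set which does not depend on $f$. The proof of Theorem~\ref{thm:main} also gives two criteria for the existence of currents. We write $\np{\,\cdot\,}$ for the non-pluripolar product, which is recalled in Section~\ref{sec:volume}.

\begin{theorem}[Morse inequality and duality]\label{thm:morse}\leavevmode
\begin{enumerate}
\item Let $\alpha,\beta$ be smooth closed $m$-positive forms, and suppose that
\[
0<c<\int_X(\alpha^m-m\,\alpha^{m-1}\wedge\beta)\wedge\omega^{n-m}.
\]
Then there is a function $u$ with analytic polar set $Z$ such that $T=\alpha-\beta+\ddbar u$ is strictly $m$-positive and $T^m\wedge\omega^{n-m}\ge c\,\omega^n$ on $X\setminus Z$.
\item The class of $\chi$ contains an $m$-positive current if and only if
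\[
\int_X\chi\wedge\np{S^{m-1}}\wedge\omega^{n-m}\ge0
\]
for every closed $m$-positive $(1,1)$-current $S$ with quasi-psh potential.
\end{enumerate}
\end{theorem}

Novelty is claimed only for $1<m<n$. For $m=n$, Theorem~\ref{thm:main} is due to Demailly. In that case Theorem~\ref{thm:morse} corresponds to conjectures of Boucksom-Demailly-P\u aun-Peternell \cite{BDPP}. Popovici \cite{Po} proved the bigness assertion, and Witt Nystr\"om \cite{WN} proved the conjectures on projective manifolds. We recall that a proof of the K\"ahler case was announced in 2026, we believe by Tosatti. We have not been able to consult it, and the argument of Proposition~\ref{prop:morse} may overlap with it.

Theorem~\ref{thm:main} is less precise than Demailly's theorem in two respects: we do not obtain $u\ge v$, and we do not describe $u$ near its polar set. We also do not prove that the solution in Corollary~\ref{cor:big} is smooth on $X\setminus Z$.

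The idea of the proof is as follows. We adjoin $n-m$ copies of a large constant $K$ to the eigenvalues, and replace $\sigma_m(\lambda)$ by $\sigma_n(\lambda,K,\dots,K)$. The admissible functions for this operator are quasi-psh, so each class has a volume defined by non-pluripolar products. We bound the derivative of this volume from below, using an equation whose background form depends slowly on the unknown function. By Newton's inequality, this lower bound differs by $O(K^{-1/2})$ from a pairing which is nonnegative on \emph{all} $m$-positive currents. Hence the volume stays positive when we move from a K\"ahler class in the direction of $\chi$. This produces quasi-psh admissible functions, and an orthogonality relation allows us to choose them close to $v$. Siu's theorem can then be applied to them.

Several ingredients come from earlier work. Polynomials of top degree play a central role in the numerical criteria of \cite{CNX}. The passage from a Morse inequality to differentiability and orthogonality follows \cite{BDPP} and Boucksom's appendix to \cite{WN}. Approximation by penalized equations is in the spirit of Berman \cite{Be} and of \cite{LN}.

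Section~\ref{sec:approx} constructs smooth approximate solutions, and Section~\ref{sec:volume} studies the volume for fixed $K$. The limit $K\to\infty$ is taken in Section~\ref{sec:limit}. Section~\ref{sec:analytic} treats the regularization of quasi-psh admissible functions, and the proofs are completed in Section~\ref{sec:proofs}.

\section{Approximate solutions}\label{sec:approx}
In this section, $p$ is either $0$ or $n-m$, and $d=m+p$. We fix a smooth nondecreasing function $\zeta$ which is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$.

\subsection{The cones}
A \emph{pair} $a=(\alpha,\kappa)$ consists of a real $(1,1)$-form and a real number. We regard it as a Hermitian matrix of size $n+p$, and set
\[
\lambda(a)=(\lambda(\alpha),\kappa,\dots,\kappa)\in\R^{n+p},\qquad P(a)=\sigma_d(\lambda(a)),\qquad e=(\omega,1).
\]
Let $\Cc=\{a:\lambda(a)\in\overline\Gamma_d\}$, and $\Cc_c=\{a\in\Cc:P(a)\ge c\}$ for $c\ge0$. By G\aa rding's theory \cite{Ga}, $\Cc$ is a convex cone containing the semipositive pairs, $P^{1/d}$ is concave on $\Cc$, and the polarization of $P$ is nonnegative on $\Cc$. Therefore
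\begin{equation}\label{eq:garding}
0\le DP(a)[b]\le P(a+b)-P(a)\le DP(a+b)[b]\qquad(a,b\in\Cc).
\end{equation}
Deleting one entry from a vector in $\overline\Gamma_k$ gives a vector in $\overline\Gamma_{k-1}$. Hence, when $p=n-m$,
\begin{equation}\label{eq:lower}
(\alpha,\kappa)\in\Cc\quad\Longrightarrow\quad \alpha\text{ is $m$-positive and }\alpha\ge-p\kappa\,\omega .
\end{equation}
Conversely, if $\lambda(\alpha)$ stays in a compact subset of $\Gamma_m$, then $(\alpha,K)$ is in the interior of $\Cc$ for all large $K$. This is seen from the leading term in $K$ of each $\sigma_l(\lambda(\alpha),K,\dots,K)$, $l\le n$.

A \emph{closed pair} is $\Theta=(\theta,K)$, with $\theta$ smooth and closed and $K$ constant. We write $\Theta_u=(\theta_u,K)$. Let $\Sc_c(\Theta)$ be the set of upper semicontinuous functions $u\not\equiv-\infty$ with $\Theta_u\in\Cc_c$ in the viscosity sense, and put $\Sc=\Sc_0$. For these convex constraints, viscosity and distributional subsolutions are the same \cite{HL}. Thus $\Sc_c(\Theta)$ is convex, closed in $L^1$, and stable under maxima. For $p=0$, the set $\Sc(\Theta)$ consists of the potentials of the $m$-positive currents $\theta_u$. For $p=n-m$, its elements are uniformly quasi-psh by \eqref{eq:lower}. For a quasi-psh function, the singular part of $\ddbar u$ is positive, so it suffices to check the constraint almost everywhere on the absolutely continuous part. Statements made almost everywhere refer to this part.

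For a pair $a$ and $h>0$, let $G(a,h)$ be the unique number $s$ with
\[
a-se\in\Cc,\qquad P(a-se)=h^d .
\]
The function $G$ is smooth. It is concave in $(a,h)$, because its hypograph is convex. Since $G(a+se,h)=G(a,h)+s$ and $P^{1/d}(b+se)\ge P^{1/d}(b)+s$ for $b\in\Cc$ and $s\ge0$, we have
\begin{equation}\label{eq:G}
\partial_\alpha G>0,\quad \tr\partial_\alpha G\le1,\quad -1\le\partial_hG<0,\qquad
G(a,c^{1/d}+\eta)\ge-\eta\quad(a\in\Cc_c,\ \eta>0).
\end{equation}
We shall use the following consequence of concavity.
\begin{equation}\label{eq:closed}
\parbox{0.86\textwidth}{An inequality $G(\Theta_u,h)\ge\psi$ holding almost everywhere is preserved under $L^1$ convergence of the functions $u$, $h$, $\psi$, if the functions $u$ are uniformly quasi-psh and the limit of $h$ is positive almost everywhere.}
\end{equation}
Indeed, each affine function tangent to $G$ gives a linear inequality between measures. We pass to the limit in it and take absolutely continuous parts.

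\subsection{A parabolic approximation}
Let $\psi(x,s)$ and $h(x,s)>0$ be smooth on $X\times\R$ and nondecreasing in $s$. Set
\[
E[\vp]=G(\Theta_\vp,h(x,\vp))-\psi(x,\vp).
\]
Evaluating at a maximum point of $w-\vp$, we see that for every constant $b$,
\begin{equation}\label{eq:comparison}
E[w]\ge b\text{ in the viscosity sense},\quad \vp\in C^\infty(X),\quad E[\vp]<b
\quad\Longrightarrow\quad w<\vp .
\end{equation}

\begin{lemma}\label{lem:flow}
Suppose that $E[\vp_-]\ge0\ge E[\vp_+]$ for some smooth functions $\vp_\pm$. Then for every $\eta>0$ there is a smooth function $\vp$ with $|E[\vp]|\le\eta$.
\end{lemma}
\begin{proof}
After lowering $\vp_-$ and raising $\vp_+$ by constants, we have $-M\le\vp_-\le0\le\vp_+\le M$ for some $M>0$. Put $\mu=\eta/(2M)$, and consider
\[
\partial_t\vp=E[\vp]-\mu\vp,\qquad \vp|_{t=0}=0 .
\]
A smooth solution exists for a short time. The maximum principle gives $|\vp|\le M$ and $|\partial_t\vp|\le Ce^{-\mu t}$. In particular $G$ is bounded along the flow, so $\Delta_\omega\vp\ge-C$.

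Let $L=G^{i\bar j}\nabla_i\nabla_{\bar j}$, where $\nabla$ is the Levi-Civita connection. The function $G$ is invariant under parallel transport, and its first derivatives are bounded by \eqref{eq:G}. Differentiating the equation and using the joint concavity of $G$, we obtain
\[
(\partial_t-L)|\nabla\vp|^2\le C(1+|\nabla\vp|^2),\qquad
\bigl((\partial_t-L)\nabla^2\vp\bigr)(\xi,\xi)\le C(1+|\nabla\vp|^2+|\nabla^2\vp|)
\]
for real unit vectors $\xi$. Since $\Delta_\omega\vp\ge-C$, the largest eigenvalue of the real Hessian controls $|\nabla^2\vp|$. The maximum principle therefore bounds $\vp$ in $C^2$ on each finite time interval. On such an interval the equation is uniformly parabolic and concave, and the Evans-Krylov and Schauder estimates \cite{Li} apply. Thus the flow exists for all time. We take $\vp=\vp(t)$ with $t$ large.
\end{proof}

\subsection{Decreasing approximations}
The next two lemmas give smooth approximations whose loss of positivity is small except where they are very negative.

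\begin{lemma}\label{lem:smoothing}
Let $v\in\Sc_c(\Theta)$. There are a constant $A$ and smooth functions $\vp_j$ decreasing to $v$ such that
\[
\Theta_{\vp_j}+Ae\in\Cc\ \text{ on }X,\qquad \Theta_{\vp_j}+j^{-1}e\in\Cc_c\ \text{ on }\{\vp_j\ge-j\}.
\]
\end{lemma}
\begin{proof}
Since $v$ is upper semicontinuous, it suffices to find, for each $j$ and each smooth $g>v$, a function $\vp$ with these two properties and $v<\vp<g$. Choose $\eps>0$ with $v<g-\eps$, and $A_0\ge0$ with $\Theta+A_0e\in\Cc_c$. Let $\eta=1/(4j)$, and take
\[
h=c^{1/d}+\eta,\qquad
\psi(x,s)=A_1\zeta\Bigl(\frac{s-g(x)+\eps}{\eps}\Bigr)-A_0\zeta(-s-j)-3\eta .
\]
For $A_1$ large, $E[g]<-\eta$. By \eqref{eq:G}, $E[v]\ge2\eta$, and $E[-M]\ge2\eta$ for large constants $M$. Lemma~\ref{lem:flow} gives $\vp$ with $|E[\vp]|\le\eta$, and $v<\vp<g$ by \eqref{eq:comparison}. Finally,
\[
G(\Theta_\vp,h)\ge-A_0\zeta(-\vp-j)-j^{-1},
\]
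which gives both properties with $A=A_0+1$.
\end{proof}

\begin{lemma}\label{lem:existence}
Assume that $\psi\ge0$, that $E[g]<0$ for some smooth $g$, and that $E[w]\ge0$ for some upper semicontinuous $w\not\equiv-\infty$. Then there are smooth functions $\vp_j<g$ decreasing to a function $u$ which lies above every such $w$. They satisfy $\Theta_{\vp_j}+Ae\in\Cc$ for a fixed $A$, and
\begin{equation}\label{eq:approxeq}
G(\Theta_{\vp_j}+\eta_je,h(x,\vp_j))=\psi(x,\vp_j)\quad\text{on }\{\vp_j\ge-j\},
\end{equation}
where $\eta_j$ are smooth functions with $0<\eta_j\le3\cdot4^{-j}$. Moreover $u\in\Sc(\Theta)$, and if $p=n-m$, then $G(\Theta_u,h(x,u))\ge\psi(x,u)$ almost everywhere.
\end{lemma}
\begin{proof}
Let $A_0=\max_X|E[0]|$ and $E_j[\vp]=E[\vp]+A_0\zeta(-\vp-j)$. Then $E_j[-j-1]\ge0$, and $E_j[g]<-3\cdot4^{-j}$ for all large $j$. For these $j$, Lemma~\ref{lem:flow} applied to $E_j+2\cdot4^{-j}$ gives $\vp_j$ with
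\[
\eta_j:=-E_j[\vp_j]\in[4^{-j},3\cdot4^{-j}].
\]
We have $E_j[w]\ge0$ and $E_j[\vp_{j+1}]\ge E_{j+1}[\vp_{j+1}]\ge-\frac34\,4^{-j}$. Hence \eqref{eq:comparison} gives $w<\vp_{j+1}<\vp_j<g$. The definition of $\eta_j$ gives \eqref{eq:approxeq} and $\Theta_{\vp_j}+(A_0+1)e\in\Cc$. The limit $u$ is quasi-subharmonic and not identically $-\infty$, so $\zeta(-\vp_j-j)\to0$ in $L^1$. The last assertions follow by weak convergence and \eqref{eq:closed}.
\end{proof}

\section{The volume of a pair}\label{sec:volume}
From now on $p=n-m$ and $d=n$, unless stated otherwise.

\subsection{Non-pluripolar products}
Let $u_i$ be quasi-psh functions, and choose $B$ with $T_i=B\omega+\ddbar u_i\ge0$. We define $\np{\ddbar u_1\wedge\dots\wedge\ddbar u_k}$ by expanding in the non-pluripolar products of the $T_i$. We use two known facts.
\begin{enumerate}
\item[(a)] These products are multilinear and local in the plurifine topology. They do not charge pluripolar sets, and their total variation is bounded in terms of $B$ and $(X,\omega)$ \cite{BEGZ}.
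\item[(b)] For smooth closed forms $\theta_i$, the integral $\int_X\np{\bigwedge_{i=1}^n(\theta_i+\ddbar u_i)}$ is unchanged if each $u_i$ is replaced by a quasi-psh function $u_i'$ with $u_i-C\le u_i'\le u_i+C$. For positive currents this is contained in \cite[Theorem 1.1]{DDL}, which extends \cite{WN2}. The general case follows by expansion.
\end{enumerate}
Expressions such as $P(\Theta_u)\omega^n$ and $DP(\Theta_u)[\Xi]\omega^n$ are sums of wedge products of powers of $\ddbar u$ with smooth forms. They thus define measures, denoted by $\np{P(\Theta_u)}$ and $\np{DP(\Theta_u)[\Xi]}$.

\begin{lemma}\label{lem:transfer}
Let $\vp_j$ be smooth functions with $\ddbar\vp_j\ge-B\omega$, decreasing to a quasi-psh function $u$. Let $\Phi_{k,j}(x,s)$ be $(n-k,n-k)$-forms, continuous on $X\times\R$, which converge locally uniformly to forms $\Phi_k$ bounded for $s\le\sup u$. If
\[
\sum_k(\ddbar\vp_j)^k\wedge\Phi_{k,j}(x,\vp_j)\ge0\quad\text{on }\{\vp_j>-j\},
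\]
then $\sum_k\np{(\ddbar u)^k}\wedge\Phi_k(x,u)\ge0$. The same holds if the products also contain $\ddbar w_j$, for a second such sequence with bounded limit.
\end{lemma}
\begin{proof}
Fix $t$ and multiply by $\zeta(\vp_j+t)$. For $j>t$ the resulting inequality holds on $X$, and we may replace $\vp_j$ in it by $\max(\vp_j,-t-1)$. These functions are uniformly bounded and decreasing, and the coefficients converge in capacity. By the Bedford-Taylor convergence theorem \cite[Theorem 4.26]{GZ}, the inequality passes to the limit. Now use plurifine locality and let $t\to\infty$.
\end{proof}

By Lemmas~\ref{lem:smoothing} and~\ref{lem:transfer}, any inequality between such expressions which is valid on $\Cc_c$ holds, as an inequality of measures, for every $u\in\Sc_c(\Theta)$. We use this without further comment.

\subsection{Monotonicity and continuity}
We call $R$ a \emph{polynomial} if $R(\alpha,\kappa)\omega^n$ is a linear combination of forms $\kappa^l\alpha^k\wedge\xi_1\wedge\dots\wedge\xi_{n-k}$, with $\xi_i$ smooth closed real $(1,1)$-forms. We call it \emph{positive} if $R\ge0$ on $\Cc$. If $\Sc(\Theta)$ is nonempty, it contains $V_\Theta=\sup\{u\in\Sc(\Theta):u\le0\}$, and we define
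\[
I_R(\Theta)=\int_X\np{R(\Theta_{V_\Theta})},\qquad \Vol=I_P,\qquad N=I_{DP[e]}.
\]
The closed pair $\Theta$ is \emph{big} if $\Sc(\Theta-\delta e)\ne\emptyset$ for some $\delta>0$. This is an open condition.

\begin{lemma}\label{lem:monotone}
Let $R$ be a positive polynomial. If $u,v\in\Sc(\Theta)$ and $u\le v+C$, then
\[
0\le\int_X\np{R(\Theta_u)}\le\int_X\np{R(\Theta_v)}\le I_R(\Theta).
\]
Moreover, $I_R$ is continuous on the set of big pairs, for the uniform norm.
\end{lemma}
\begin{proof}
The function $u_j=\max(u,v-j)$ lies in $\Sc(\Theta)$ and has the same singularities as $v$. By (b), positivity and locality,
\[
\int_X\np{R(\Theta_v)}=\int_X\np{R(\Theta_{u_j})}\ge\int_{\{u>v-j\}}\np{R(\Theta_u)}.
\]
Letting $j\to\infty$ proves the monotonicity, and the bound by $I_R(\Theta)$ is a special case.

Next let $w\in\Sc(\Theta-\delta e)$, and let $\Theta',\Theta''$ be closed pairs lying between $\Theta-\eps e$ and $\Theta+\eps e$. For $s=2\eps/\delta<1$, the function $u=(1-s)V_{\Theta'}+sw$ belongs to $\Sc(\Theta-\eps e)\subset\Sc(\Theta'')$. By (a),
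\[
I_R(\Theta'')\ge\int_X\np{R(\Theta''_u)}\ge I_R(\Theta')-C(s+\eps).
\]
Exchanging $\Theta'$ and $\Theta''$ gives the continuity.
\end{proof}

\subsection{The Morse inequality for pairs}

\begin{proposition}\label{prop:morse}
Let $\Theta$ be big, let $\tau\ge0$, and suppose that $0<c<\Vol(\Theta)-\tau N(\Theta)$. Then $\Sc_c(\Theta-\tau e)\neq\emptyset$. In particular, $\Vol(\Theta-\tau e)\ge c$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:monotone}, we can choose $0<\eta<c^{1/n}$ such that $\Theta-\eta e$ is big and
\begin{equation}\label{eq:choice}
\Vol(\Theta-\eta e)>c+\tau N(\Theta).
\end{equation}
Let $V=V_{\Theta-\eta e}$, so that $G(\Theta_V,\eta)\ge0$. Choose smooth nondecreasing functions $\psi,h$ on $\R$ with
\[
(\psi,h)=(0,\eta)\text{ on }(-\infty,-1],\qquad (\psi,h)(0)=(\tau,c^{1/n}),\qquad \psi(1)>\max_XG(\Theta,\eta).
\]
For $\eps>0$, consider
\[
E[\vp]=G(\Theta_\vp,h(\eps\vp))-\psi(\eps\vp).
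\]
Then $E[1/\eps]<0$ and $E[V-1/\eps]\ge0$. Let $\vp_j$ and $u=u_\eps\in\Sc(\Theta)$ be given by Lemma~\ref{lem:existence}. Since $u\ge V-1/\eps$,
\begin{equation}\label{eq:masslower}
\int_X\np{P(\Theta_u)}\ge\int_X\np{P(\Theta_V)}\ge\Vol(\Theta-\eta e).
\end{equation}

On $\{\vp_j\ge-j\}$, the pair $a=\Theta_{\vp_j}+\eta_je$ satisfies $a-\psi e\in\Cc$ and $P(a-\psi e)=h^n$, where $\psi,h$ are evaluated at $\eps\vp_j$. As $\psi\ge0$, \eqref{eq:garding} gives $P(a)\le h^n+\psi\,DP(a)[e]$. By Lemma~\ref{lem:transfer},
\[
\np{P(\Theta_u)}\le h(\eps u)^n\omega^n+\psi(\eps u)\np{DP(\Theta_u)[e]}.
\]
If $u\le0$ on $X$, the right side has mass at most $c+\tau N(\Theta)$. This contradicts \eqref{eq:choice} and \eqref{eq:masslower}. Hence $\sup_Xu_\eps>0$ for every $\eps$.

It follows that $w_\eps=u_\eps-\sup_Xu_\eps\le u_\eps$, and therefore
\[
G(\Theta_{w_\eps},h(\eps w_\eps))\ge\psi(\eps w_\eps)\quad\text{almost everywhere}.
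\]
The functions $w_\eps$ are normalized and uniformly quasi-psh. Along a sequence $\eps\to0$, they converge in $L^1$ and almost everywhere to a quasi-psh function $w$. Then $\eps w_\eps\to0$ almost everywhere, and \eqref{eq:closed} gives $G(\Theta_w,c^{1/n})\ge\tau$. This says that $w\in\Sc_c(\Theta-\tau e)$.
\end{proof}

\begin{corollary}\label{cor:derivative}
If $\Theta$ is big and $\Xi$ is any closed pair, then
\begin{equation}\label{eq:derivative}
\liminf_{t\to0^+}\frac{\Vol(\Theta+t\Xi)-\Vol(\Theta)}t\ge I_{DP[\Xi]}(\Theta).
\end{equation}
In particular,
\begin{equation}\label{eq:orthogonality}
I_{DP[\Theta]}(\Theta)\le n\Vol(\Theta).
\end{equation}
\end{corollary}
\begin{proof}
Choose $B>0$ with $\Xi+Be\ge0$, and put $\Theta^t=\Theta+t(\Xi+Be)$. Since $V_\Theta\in\Sc(\Theta^t)$, \eqref{eq:garding} gives
\[
\Vol(\Theta^t)\ge\Vol(\Theta)+tI_{DP[\Xi]}(\Theta)+tBN(\Theta).
\]
For small $t$, Proposition~\ref{prop:morse} gives $\Vol(\Theta+t\Xi)\ge\Vol(\Theta^t)-tBN(\Theta^t)$. As $N(\Theta^t)\to N(\Theta)$, we obtain \eqref{eq:derivative}. For \eqref{eq:orthogonality}, take $\Xi=\Theta$ and use that $\Vol$ is homogeneous of degree $n$.
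\end{proof}

\section{Approximation by quasi-plurisubharmonic functions}\label{sec:limit}
The goal of this section is the following statement.

\begin{proposition}\label{prop:density}
Let $\chi_v$ be an $m$-positive current. There are quasi-psh functions $u_k$ converging to $v$ in $L^1$ such that $\chi_{u_k}+k^{-1}\omega$ is $m$-positive.
\end{proposition}

For $u\in\Sc(\theta,K)$, we write
\[
\Omega_u=\np{\theta_u^{m-1}}\wedge\omega^{n-m},\qquad \mu_u=\omega\wedge\Omega_u .
\]
By \eqref{eq:lower} and G\aa rding's inequality, $\xi\wedge\Omega_u\ge0$ on any open set where the smooth form $\xi$ is $m$-positive.

\subsection{The linearized operator for large $K$}
For $K\ge1$ and $0\le j\le p$, let $\lambda^j$ be the vector $\lambda(\alpha)$ followed by $j$ copies of $K$. Define
\[
F_j(\alpha)=K^{-j}\sigma_{m+j}(\lambda^j),\qquad H_j(\alpha)=K^{-j}\sigma_{m+j-1}(\lambda^j).
\]
Thus $F_0=\sigma_m$ and $F_p=K^{-p}P(\cdot,K)$. If $(\alpha,K)\in\Cc$, then $\lambda^j\in\overline\Gamma_{m+j}$, so $F_j,H_j\ge0$.

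\begin{lemma}\label{lem:algebra}
Let $(\alpha,K)\in\Cc$ with $K\ge1$. For every real $(1,1)$-form $\gamma$ and every $M>0$,
\begin{gather}
|DF_p(\alpha)[\gamma]-D\sigma_m(\alpha)[\gamma]|\le C(n)K^{-1/2}|\gamma|\sum_{j<p}(F_j+H_j)(\alpha),\label{eq:linear}\\
F_j(\alpha)\ge\min\{F_p(\alpha),M\}-C(n,M)K^{-m/n}\qquad(0\le j\le p).\label{eq:values}
\end{gather}
\end{lemma}
\begin{proof}
Fix $j<p$ and $i\le n$, and put $k=m+j$. Write $\sigma_l=\sigma_l(\lambda^j)$, and let $s_l$ be the same function with the $i$-th entry deleted. Then
\begin{equation}\label{eq:step}
F_{j+1}-F_j=K^{-j-1}\sigma_{k+1},\qquad \partial_{\lambda_i}(F_{j+1}-F_j)=K^{-j-1}s_k .
\end{equation}
We have $0\le s_{k-1}\le C\sigma_{k-1}$, and $F_{j+1}\ge0$ means that $-\sigma_{k+1}\le K\sigma_k$. Newton's inequality gives $s_{k-1}s_{k+1}\le\frac k{k+1}s_k^2$. Using $\sigma_l=s_l+\lambda_is_{l-1}$, we find
\[
\frac{s_k^2}{k+1}\le s_k^2-s_{k-1}s_{k+1}=s_k\sigma_k-s_{k-1}\sigma_{k+1}
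\le|s_k|\sigma_k+CK\sigma_{k-1}\sigma_k .
\]
Hence $|s_k|\le C\sqrt K(\sigma_k+\sigma_{k-1})$. Summing \eqref{eq:step} over $j$, in a frame which diagonalizes $\alpha$, gives \eqref{eq:linear}.

Next, $\sigma_{k+1}\le C\sigma_k^{1+1/k}$. This is trivial if $\sigma_{k+1}\le0$, and is Maclaurin's inequality otherwise. Thus $F_{j+1}\le F_j+CK^{-m/k}F_j^{1+1/k}$, so that
\[
\min\{F_{j+1},M\}\le\min\{F_j,M\}+C(n,M)K^{-m/n}.
\]
Iterating this inequality proves \eqref{eq:values}.
\end{proof}

\begin{lemma}\label{lem:error}
Let $\theta\le B\omega$ with $B>0$, let $K\ge1$, and let $u\in\Sc(\theta,K)$. For every smooth real $(1,1)$-form $\gamma$,
\[
\Bigl|\int_X\np{DF_p(\theta_u)[\gamma]}-m\tbinom nm\int_X\gamma\wedge\Omega_u\Bigr|\le C(n,B)K^{-1/2}\sup_X|\gamma| .
\]
\end{lemma}
\begin{proof}
Both $u$ and $0$ belong to $\Sc(B\omega,K)$. The functions $F_j$ and $H_j$ are nondecreasing in $\alpha$ on the cone. By Lemma~\ref{lem:monotone},
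\[
\int_X\np{(F_j+H_j)(\theta_u)}\le\int_X\np{(F_j+H_j)(B\omega+\ddbar u)}\le(F_j+H_j)(B\omega)\le C(n,B).
\]
It remains to integrate \eqref{eq:linear}.
\end{proof}

\subsection{Pairing with an arbitrary $m$-positive current}
In the next lemma, $v$ is not assumed to be quasi-psh.

\begin{lemma}\label{lem:test}
Let $\chi_v$ be an $m$-positive current, and let $u\in\Sc(\theta,K)$. Then
\begin{equation}\label{eq:test1}
\int_X\chi\wedge\Omega_u\ge0 .
\end{equation}
If $\theta=\chi+\delta\omega$ with $\delta>0$, and $g>v$ is smooth, then
\begin{equation}\label{eq:test2}
\int_X\theta\wedge\Omega_u\ge\int_{\{u\ge g\}}\np{\theta_u^m}\wedge\omega^{n-m}+\delta\,\mu_u(\{u\le v\}).
\end{equation}
\end{lemma}
\begin{proof}
Lemma~\ref{lem:smoothing}, with $p=0$, gives smooth functions $\vp_j$ decreasing to $v$. Since $\{\vp_j\le-j\}\subset\{v\le-j\}$, they satisfy
\begin{equation}\label{eq:loss}
\chi_{\vp_j}\wedge\Omega_u\ge-\bigl(j^{-1}+A\mathbf 1_{\{v\le-j\}}\bigr)\mu_u .
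\end{equation}

We claim that $\mu_u(\{v=-\infty\})=0$. To prove this, we may subtract constants and assume $u\le0$ and $\vp_j\le0$. Choose $B$ such that $\theta\le B\omega$, $\ddbar u\ge-B\omega$, and all the forms $\beta_j=B\omega+\ddbar\vp_j$ are $m$-positive. Fix $t>0$ and let $T=B\omega+\ddbar\max(u,-t)$. For $1\le k\le m-1$, the measure $\beta_j\wedge T^{k-1}\wedge\omega^{n-k}$ is nonnegative, by G\aa rding's inequality and local smoothing of $T$. Its mass is $B^k$. Integration by parts therefore gives
\[
\int_X(-\vp_j)T^k\wedge\omega^{n-k}\le B\int_X(-\vp_j)T^{k-1}\wedge\omega^{n-k+1}+tB^k .
\]
By induction and monotone convergence, $v$ is integrable with respect to $T^{m-1}\wedge\omega^{n-m+1}$. This measure dominates $\mu_u$ on $\{u>-t\}$, because $\sigma_{m-1}$ is nondecreasing on $\overline\Gamma_m$. Letting $t\to\infty$ proves the claim. Thus the right side of \eqref{eq:loss} tends to zero in mass. By (b), $\int\chi\wedge\Omega_u=\int\chi_{\vp_j}\wedge\Omega_u$, and \eqref{eq:test1} follows.

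For \eqref{eq:test2}, choose $\eps>0$ such that $\vp_j<g-\eps$ for large $j$. Let $\rho$ be the convex function with $\rho(0)=0$ and $\rho'(s)=\zeta(s/\eps)$. The function $w=\vp_j+\rho(u-\vp_j)$ is bounded and quasi-psh. When $u$ is smooth, $\theta_w\ge\rho'\theta_u+(1-\rho')\theta_{\vp_j}$, where $\rho'=\rho'(u-\vp_j)$. We apply this to the approximations of $u$ from Lemma~\ref{lem:smoothing}. Lemma~\ref{lem:transfer} and (b) then give
\[
\int_X\theta\wedge\Omega_u=\int_X\np{\theta_w\wedge\theta_u^{m-1}}\wedge\omega^{n-m}
\ge\int_X\rho'\np{\theta_u^m}\wedge\omega^{n-m}+\int_X(1-\rho')\,\theta_{\vp_j}\wedge\Omega_u .
\]
Here $\rho'=1$ on $\{u\ge g\}$ and $\rho'=0$ on $\{u\le v\}$. We substitute $\theta_{\vp_j}=\chi_{\vp_j}+\delta\omega$, use \eqref{eq:loss}, and let $j\to\infty$.
\end{proof}

\subsection{The continuity argument}
Below, $o(1)$ denotes a constant which tends to zero as $K\to\infty$, with the other data fixed.

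\begin{lemma}\label{lem:path}
Let $\alpha,\gamma$ be smooth closed forms, with $\alpha$ strictly $m$-positive, and let $0\le b<\int_X\alpha^m\wedge\omega^{n-m}$. Suppose that, for all large $K$,
\[
m\int_X\gamma\wedge\Omega_u\ge-b\qquad\text{for all }t\in[0,1]\text{ and }u\in\Sc(\alpha+t\gamma,K).
\]
Then $(\alpha+\gamma,K)$ is big for all large $K$, and
\[
K^{-p}\Vol(\alpha+\gamma,K)\ge\tbinom nm\Bigl(\int_X\alpha^m\wedge\omega^{n-m}-b\Bigr)-o(1).
\]
\end{lemma}
\begin{proof}
Put $\Theta^t=(\alpha+t\gamma,K)$ and $y(t)=K^{-p}\Vol(\Theta^t)$. For large $K$, the pair $\Theta^0$ is big, $V_{\Theta^0}=0$, and $y(0)=\binom nm\int\alpha^m\wedge\omega^{n-m}+o(1)$. Let $J\subset[0,1]$ be the maximal interval containing $0$ on which $\Theta^t$ is big. The function $y$ is continuous on $J$. By \eqref{eq:derivative} with $\Xi=(\gamma,0)$ and Lemma~\ref{lem:error}, its lower right derivative is at least $-\binom nmb-CK^{-1/2}$, where $C$ is independent of $t$ and $K$. Hence the asserted lower bound holds for $y(t)$ at every $t\in J$.

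Fix $K$ so large that this bound is positive. By (a), $N(\Theta^t)$ is bounded on $J$. Proposition~\ref{prop:morse} then gives $\tau>0$ such that $\Sc(\Theta^t-\tau e)\ne\emptyset$ for all $t\in J$. Thus $\Theta^{t'}$ is big whenever $t'$ is within a fixed distance of $J$, and so $J=[0,1]$.
\end{proof}

\subsection{Proof of the approximation}
\begin{proof}[Proof of Proposition~\ref{prop:density}]
Fix $\delta\in(0,1]$ and a smooth function $g>v$. Put $\theta=\chi+\delta\omega$ and $\Theta=(\theta,K)$. We shall find $K$ and $u\in\Sc(\Theta)$ with
\begin{equation}\label{eq:goal}
u\le g+\delta,\qquad \int_{\{u\le v\}}\omega^n\le\delta .
\end{equation}
This suffices. Indeed, taking $\delta=1/k$ and letting $g$ decrease to $v$, we obtain functions $u_k$ converging to $v$ in measure. They are uniformly bounded above and satisfy $\Delta_\omega u_k\ge-C$, so they converge in $L^1$. The other required properties follow from \eqref{eq:lower}.

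By \eqref{eq:test1}, Lemma~\ref{lem:path} applies with $\alpha=\delta\omega$, $\gamma=\chi$ and $b=0$. Thus $\Theta$ is big and $\Vol(\Theta)\ge K^p\delta^m/2$ for large $K$. Let $0<c<\delta^m/2$ and $t>0$ be constants to be chosen. Take a bounded, smooth, nondecreasing function $f>0$ on $\R$ with
\[
f(-\infty)=0,\qquad f=c\ \text{ on }[-t,0],\qquad f(\delta)>\sup_{K\ge1}\max_XF_p(\theta_g).
\]
We use Lemma~\ref{lem:existence} with $\psi=0$ and $h(x,s)^n=K^pf(s-g(x))$. The last condition on $f$ gives $E[g+\delta]<0$. Choose $\delta_0>0$ and $w\in\Sc(\Theta-\delta_0e)$. For $0<s<1$, the function $w_s=(1-s)V_\Theta+sw$ lies in $\Sc(\Theta-s\delta_0e)$. Since $f(-\infty)=0$, we have $E[w_s-C_s]\ge0$ for a large constant $C_s$. We obtain $u\in\Sc(\Theta)$ with
\[
w_s-C_s\le u\le g+\delta\qquad(0<s<1).
\]
Lemma~\ref{lem:monotone} and (a), with $s\to0$, show that
\begin{equation}\label{eq:full}
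\int_X\np{R(\Theta_u)}=I_R(\Theta)
\end{equation}
for every positive polynomial $R$. By linearity, this also holds for $R=DP[\Xi]$ and every closed pair $\Xi$.

Write $f_u=f(u-g)$. We apply \eqref{eq:values} and Maclaurin's inequality to the pairs in \eqref{eq:approxeq}, and pass to the limit by Lemma~\ref{lem:transfer}. This gives
\begin{equation}\label{eq:measures}
\np{F_p(\theta_u)}=f_u\omega^n,\qquad \np{F_j(\theta_u)}\ge(f_u-o(1))\omega^n,\qquad
\mu_u\ge C^{-1}(f_u-o(1))_+^{1-1/m}\omega^n,
\end{equation}
where $C=C(n)$. By \eqref{eq:full}, $\int f_u\omega^n\ge\delta^m/2>c$, so $u>g$ somewhere. Since $\Delta_\omega u\ge-\tr_\omega\theta$ and $u\le g+1$, Green's formula gives
\begin{equation}\label{eq:L1}
\|u-g\|_{L^1}\le C_1,
\end{equation}
with $C_1$ independent of $c$, $t$, $f$ and $K$.

We now use orthogonality. We have $K^{-p}DP(\alpha,K)[\Theta]=DF_p(\alpha)[\theta]+pF_{p-1}(\alpha)$, where the last term is absent if $p=0$. Hence \eqref{eq:orthogonality}, \eqref{eq:full} and \eqref{eq:measures} give
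\[
\int_X\np{DF_p(\theta_u)[\theta]}\le(n-p)\int_Xf_u\omega^n+o(1).
\]
Since $n-p=m$, Lemma~\ref{lem:error} yields
\[
\tbinom nm\int_X\theta\wedge\Omega_u\le\int_Xf_u\omega^n+o(1).
\]
On the other hand, \eqref{eq:test2} and \eqref{eq:measures} with $j=0$ give
\[
\tbinom nm\int_X\theta\wedge\Omega_u\ge\int_{\{u\ge g\}}f_u\omega^n-o(1)+\delta\,\mu_u(\{u\le v\}).
\]
Since $f_u\le c$ on $\{u<g\}$, it follows that $\delta\,\mu_u(\{u\le v\})\le c+o(1)$. On $\{u\ge g-t\}$ we have $f_u\ge c$. The last inequality in \eqref{eq:measures}, together with \eqref{eq:L1}, therefore gives for large $K$
\[
\int_{\{u\le v\}}\omega^n\le\frac{C_1}t+\frac{C(n)\,c^{1/m}}\delta .
\]
Choosing $t$ large and $c$ small, and then $K$ large, we obtain \eqref{eq:goal}.
\end{proof}

\section{Analytic polar sets}\label{sec:analytic}
It remains to regularize a quasi-psh function while retaining its $m$-positivity. We use Kiselman's minimum principle \cite{Ki}, as in \cite{De94}, and glue local approximations as in \cite{BK}. Such gluing was applied to the $J$-equation by G.~Chen \cite{Ch}. The point which permits the use of the minimum principle here is that, for a form bounded from below, $m$-positivity is detected by a bounded form lying beneath it.

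\begin{lemma}\label{lem:truncation}
Given $B,\eps>0$ and $c\ge0$, there is $L$ with the following property. If $\alpha\ge-B\omega$ is $m$-positive at a point and $\sigma_m(\alpha)\ge c$, then $\alpha+\eps\omega\ge\beta$ for some $m$-positive $\beta$ with $\sigma_m(\beta)\ge c$ and $-L\omega\le\beta\le L\omega$.
\end{lemma}
\begin{proof}
Consider the points of $\eps\mathbb Z^n\cap[-B,\infty)^n$ which lie in $\overline\Gamma_m\cap\{\sigma_m\ge c\}$. By Dickson's lemma, this set has finitely many minimal elements for the componentwise order. Rounding the eigenvalues of $\alpha$ upward gives a point of the set. We take a minimal element below that point as the eigenvalues of $\beta$, in a frame which diagonalizes $\alpha$.
\end{proof}

\begin{proposition}\label{prop:analytic}
Let $u$ be quasi-psh, and suppose that $\theta_u$ is $m$-positive with $\sigma_m(\theta_u)\ge c\ge0$ almost everywhere. For every $\eps>0$, there is a function $\tilde u$ with analytic polar set such that $\|\tilde u-u\|_{L^1}<\eps$, the current $\theta_{\tilde u}+\eps\omega$ is $m$-positive, and $\sigma_m(\theta_{\tilde u}+\eps\omega)\ge c$ outside the polar set.
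\end{proposition}
\begin{proof}
It suffices to prove this with a loss of $7\eps\omega$. Take $L$ from Lemma~\ref{lem:truncation}, and let $\Bc_x$ be the set of forms $\beta-\theta(x)$, with $\beta$ as in that lemma. These sets are compact and convex, and they depend continuously on $x$. Say that a quasi-psh function $w$ has \emph{type $k$} if $\ddbar w+k\eps\omega$ dominates an element of $\Bc_x$ at almost every $x$. Then $u$ has type $1$, and each type is preserved by maxima and regularized maxima.

In a coordinate ball centered at $x_0$, define \emph{frozen type $k$} in the same way, using the constant data $\Bc=\Bc_{x_0}$ and $\omega_0=\omega(x_0)$. We take $\omega_0$ to be Euclidean. Frozen types are also preserved by convolution. On sufficiently small balls, passing between the two notions changes $k\le7$ by an arbitrarily small amount. Fix finitely many such balls $U_i$ on which the change is at most $1$, and balls $U_i'\Subset U_i''\Subset U_i$ such that the $U_i'$ cover $X$.

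\emph{The local construction.} In $U_i$, the function $u$ has frozen type $2$. Let $L'$ bound the norms of the elements $\beta'$ of $\Bc-2\eps\omega_0$, for all $i$, and put $M=L'+L'^2/\eps$. Regarding $\beta'$ as a Hermitian form, we have
\[
\beta'(\xi+\tau y)+M|\tau|^2\ge\beta'(\xi)-\eps|\xi|^2\qquad(\xi\in\mathbb C^n,\ \tau\in\mathbb C,\ |y|\le1).
\]
Consequently, the Levi form of $(z,w)\mapsto u(z+e^wy)+M|e^w|^2$ dominates the pull-back, under $(z,w)\mapsto z$, of an element of $\Bc-3\eps\omega_0$. For nonsmooth $u$ this holds in the weak sense, by convolution. This condition on a function of $(z,w)$ is closed, convex and translation invariant, and it passes to upper envelopes. It therefore holds for
\[
W_i(z,s)=\sup_{|z'-z|\le e^s}u(z')+Me^{2s},\qquad s=\Rea w .
\]
In particular, $W_i$ is convex in $s$. By the inclusion of balls with nearby centers, it is then continuous in $(z,s)$. For $\nu>0$ and $s_0$ very negative, define on $U_i''$
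\[
u_i(z)=\inf_{s\le s_0}\{W_i(z,s)-\nu(s-s_0)\},\qquad\text{so that}\quad u\le u_i\le W_i(\cdot,s_0).
\]

We claim that $u_i$ has frozen type $3$. Restrict $s$ to an interval $(s_1,s_0)$, convolve $W_i-\nu(s-s_0)$, and add a small multiple of a function of $s$ which has positive second derivative and tends to $+\infty$ at both ends. The resulting smooth function $W$ satisfies the same condition on its Levi form. Its infimum is attained at a smooth function $s(z)$, and the Levi form of the infimum is
\[
W_{k\bar l}-W_{ks}W_{s\bar l}/W_{ss}.
\]
Evaluated on $\xi$, this is the minimum over $\tau$ of the Levi form of $W$ on $(\xi,\tau)$. Hence it dominates an element of $\Bc-3\eps\omega_0$. Removing the approximations and letting $s_1\to-\infty$ proves the claim. Thus $u_i$ has type $4$.

Let $Z$ be the set where the Lelong number of $u$ is at least $\nu$. By Siu's theorem \cite{Siu}, it is a proper analytic subset. The Lelong number at $z$ is the slope of $W_i(z,\cdot)$ at $-\infty$. So if $z\notin Z$, there are $s_1<s_2\le s_0$ with $W_i(z,s_1)-\nu s_1>W_i(z,s_2)-\nu s_2$. This inequality persists near $z$, and by convexity the infimum defining $u_i$ may there be taken over $[s_1,s_0]$. Thus $u_i$ is finite and continuous outside $Z$.

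\emph{Gluing.} The coordinate changes are Lipschitz. Hence there is $\Lambda>0$, independent of $\nu$ and $s_0$, such that $W_i(x,s-\Lambda)\le W_j(x,s)$ on $U_i''\cap U_j''$. It follows that $u_i\le u_j+\nu\Lambda$. Choose smooth functions $-1\le\rho_i\le0$, equal to $0$ on $U_i'$ and to $-1$ near $\partial U_i''$, and put
\[
\hat u(x)=\max\{u_i(x)+\nu(\Lambda+1)\rho_i(x):x\in U_i''\}.
\]
Near $\partial U_i''$, the $i$-th term can be omitted. For small $\nu$, the function $\hat u$ therefore has type $5$ on $X$, and it is continuous outside $Z$. It converges to $u$ in $L^1$ as $s_0\to-\infty$.

Richberg's construction \cite[Chapter I, \S5.E]{DeB} uses only local convolutions, small cutoff terms and regularized maxima. It thus gives a smooth function of type $6$ on $X\setminus Z$, uniformly as close to $\hat u$ as we wish. This function is bounded above and its complex Hessian is bounded below, so it extends to a quasi-psh function on $X$. Finally, add a small multiple of a quasi-psh function which is smooth outside $Z$ and equal to $-\infty$ on $Z$ \cite[Lemma 2.1]{DP}. The result has type $7$ and analytic polar set $Z$.
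\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:density} gives a quasi-psh function within $\eps/2$ of $v$ in $L^1$, with a loss of at most $\eps\omega/2$. Apply Proposition~\ref{prop:analytic} to it, with $\theta=\chi+\eps\omega/2$, $c=0$, and $\eps/2$ in place of $\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:big}]
For some $\delta>0$, the class of $\chi-2\delta\omega$ contains an $m$-positive current. Theorem~\ref{thm:main} gives $\ub$ with analytic polar set $Z$ such that $\chi_{\ub}-\delta\omega$ is $m$-positive.

Apply Lemma~\ref{lem:existence} with $p=0$, $\psi=0$ and $h(x,s)^m=\binom nme^sf(x)$. For large $C$ we have $E[C]<0$ and $E[\ub-C]\ge0$. We obtain $\vp_j$ decreasing to $u$, with $\chi_u$ being $m$-positive and $\ub-C\le u\le C$. On any ball relatively compact in $X\setminus Z$, and for large $j$, the form $\chi_{\vp_j}+\eta_j\omega$ is $m$-positive and
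\[
(\chi_{\vp_j}+\eta_j\omega)^m\wedge\omega^{n-m}=e^{\vp_j}f\omega^n .
\]
For uniformly bounded $m$-subharmonic functions, the mixed Hessian measures have locally bounded mass, and Hessian measures converge along decreasing sequences \cite{KN}. By the first fact, replacing $\eta_j$ by the constant $3\cdot4^{-j}$ changes the left side by a measure tending locally to zero. The second fact, applied to local potentials, then gives the equation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:morse}]
(1) Replace $\alpha$ and $\beta$ by $\alpha+\eps\omega$ and $\beta+3\eps\omega$, with $\eps$ so small that the hypothesis persists. Both forms are now strictly $m$-positive, so $(\alpha,K),(\beta,K)\in\Cc$ for large $K$. If $u\in\Sc(\alpha-t\beta,K)$ and $0\le t\le1$, then $u$ and $0$ belong to $\Sc(\alpha,2K)$. By G\aa rding's inequality and Lemma~\ref{lem:monotone},
\[
\int_X\beta\wedge\Omega_u\le\int_X\beta\wedge\np{\alpha_u^{m-1}}\wedge\omega^{n-m}\le\int_X\beta\wedge\alpha^{m-1}\wedge\omega^{n-m}.
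\]
Thus Lemma~\ref{lem:path} applies with $\gamma=-\beta$ and $b=m\int\beta\wedge\alpha^{m-1}\wedge\omega^{n-m}$. For some $c'>c$ and all large $K$, the pair $(\alpha-\beta,K)$ is big, with volume greater than $\binom nmc'K^p$. Proposition~\ref{prop:morse}, with $\tau=0$, gives $w\in\Sc(\alpha-\beta,K)$ such that $F_p(\alpha_w-\beta)\ge\binom nmc'$ almost everywhere. By \eqref{eq:values}, $\sigma_m(\alpha_w-\beta)\ge\binom nmc$ if $K$ is large. Now apply Proposition~\ref{prop:analytic}. It uses $\eps\omega$ of the margin $2\eps\omega$ introduced at the start, and the remaining $\eps\omega$ gives strict $m$-positivity.

(2) Suppose that the class of $\chi$ contains an $m$-positive current, and let $S=\theta_u$ be as in the statement. By Lemma~\ref{lem:truncation}, $S+2\eps\omega$ dominates almost everywhere a form whose eigenvalues lie in a fixed compact subset of $\Gamma_m$. Hence $u\in\Sc(\theta+2\eps\omega,K)$ for large $K$. By \eqref{eq:test1},
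\[
\int_X\chi\wedge\np{(S+2\eps\omega)^{m-1}}\wedge\omega^{n-m}\ge0,
\]
and we let $\eps\to0$.

Conversely, suppose that all these pairings are nonnegative. By \eqref{eq:lower}, Lemma~\ref{lem:path} applies with $\alpha=\delta\omega$, $\gamma=\chi$ and $b=0$. So the class of $\chi+\delta\omega$ contains an $m$-positive current for every $\delta>0$. The potentials, normalized to have supremum zero, have a uniform lower bound on their Laplacians. A subsequence converges in $L^1$ as $\delta\to0$, and the limit defines an $m$-positive current in the class of $\chi$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Be} R. Berman, \emph{From Monge-Amp\`ere equations to envelopes and geodesic rays in the zero temperature limit}, Math. Z. 291 (2019).
\bibitem{Bl} Z. B\l ocki, \emph{Weak solutions to the complex Hessian equation}, Ann. Inst. Fourier 55 (2005).
\bibitem{BK} Z. B\l ocki and S. Ko\l odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007).
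\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).
\bibitem{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Monge-Amp\`ere equations in big cohomology classes}, Acta Math. 205 (2010).
\bibitem{Ch} G. Chen, \emph{The J-equation and the supercritical deformed Hermitian-Yang-Mills equation}, Invent. Math. 225 (2021).
\bibitem{CNX} G. Chen, S. Nie and Y. Xu, \emph{A numerical criterion for complex Hessian type equations on projective manifolds}, arXiv:2608.03815.
\bibitem{DDL} T. Darvas, E. Di Nezza and C. H. Lu, \emph{Monotonicity of nonpluripolar products and complex Monge-Amp\`ere equations with prescribed singularity}, Anal. PDE 11 (2018).
\bibitem{De92} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).
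\bibitem{De94} J.-P. Demailly, \emph{Regularization of closed positive currents of type $(1,1)$ by the flow of a Chern connection}, Aspects Math. E26, Vieweg, 1994.
\bibitem{DeB} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.
\bibitem{DP} J.-P. Demailly and M. P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).
\bibitem{DK} S. Dinew and S. Ko\l odziej, \emph{Liouville and Calabi-Yau type theorems for complex Hessian equations}, Amer. J. Math. 139 (2017).
\bibitem{FLZZ} J. Fu, X. Li, D. Zhang and Z. Zhang, \emph{Nakai-Moishezon type criteria for Hessian type equations on compact K\"ahler manifolds}, arXiv:2609.40238.
\bibitem{FLZZ2} J. Fu, X. Li, D. Zhang and Z. Zhang, \emph{On semistable Hessian type equations}, arXiv:2611.41861.
\bibitem{Ga} L. G\aa rding, \emph{An inequality for hyperbolic polynomials}, J. Math. Mech. 8 (1959).
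\bibitem{GZ} V. Guedj and A. Zeriahi, \emph{Degenerate complex Monge-Amp\`ere equations}, EMS Tracts in Mathematics 26, 2017.
\bibitem{GS} B. Guo and J. Song, \emph{Stability and gradient estimates for fully nonlinear elliptic equations on hermitian manifolds}, arXiv:2609.39726.
\bibitem{HL} F. R. Harvey and H. B. Lawson, \emph{The equivalence of viscosity and distributional subsolutions for convex subequations: a strong Bellman principle}, Bull. Braz. Math. Soc. 44 (2013).
\bibitem{HMW} Z. Hou, X.-N. Ma and D. Wu, \emph{A second order estimate for complex Hessian equations on a compact K\"ahler manifold}, Math. Res. Lett. 17 (2010).
\bibitem{Ki} C. O. Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. 49 (1978).
\bibitem{KN} S. Ko\l odziej and N. C. Nguyen, \emph{Complex Hessian measures with respect to a background Hermitian form}, arXiv:2308.10405.
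\bibitem{Li} G. Lieberman, \emph{Second order parabolic differential equations}, World Scientific, 1996.
\bibitem{LN} C. H. Lu and V.-D. Nguyen, \emph{Degenerate complex Hessian equations on compact K\"ahler manifolds}, Indiana Univ. Math. J. 64 (2015).
\bibitem{Int} \emph{Optimal integrability of $m$-subharmonic functions, complex Hessian equations and applications}, preprint, arXiv:2612.11316.
\bibitem{Pl} S. Pli\'s, \emph{The smoothing of $m$-subharmonic functions}, arXiv:1312.1906.
\bibitem{Po} D. Popovici, \emph{Sufficient bigness criterion for differences of two nef classes}, Math. Ann. 364 (2016).
\bibitem{Siu} Y.-T. Siu, \emph{Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. 27 (1974).
\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Fully non-linear elliptic equations on compact Hermitian manifolds}, J. Differential Geom. 109 (2018).
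\bibitem{WN} D. Witt Nystr\"om, \emph{Duality between the pseudoeffective and the movable cone on a projective manifold}, with an appendix by S. Boucksom, J. Amer. Math. Soc. 32 (2019).
\bibitem{WN2} D. Witt Nystr\"om, \emph{Monotonicity of non-pluripolar Monge-Amp\`ere masses}, Indiana Univ. Math. J. 68 (2019).
\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).
\end{thebibliography}

\end{document}
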